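\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\zz}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ab}{\operatorname{ab}}
\newcommand{\In}{\operatorname{In}}
\newcommand{\gate}[2]{\langle #1\,;#2\rangle}

\begin{document}

\title[RAAG recognition up to quasi-isometry]{Coarse medians on Bestvina--Brady groups\\ and the RAAG recognition problem\\ up to quasi-isometry}
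\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Bestvina--Brady group that is quasi-isometric to a right-angled Artin group (RAAG) is itself a RAAG. The same conclusion holds if the group is quasi-isometric to a CAT(0) cube complex, is hierarchically hyperbolic, or merely admits a coarse median. All of this happens exactly when the defining graph is dually chordal. More generally, a finitely generated normal subgroup of a RAAG admits a coarse median if and only if it is the fundamental group of a compact special cube complex. The proofs rest on a restriction on how flats of arbitrary dimensions can intersect in an asymptotic cone of a coarse median group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite simplicial graph $\Gamma$ with vertex set $V$ determines the \emph{right-angled Artin group} (RAAG)
\[
A_\Gamma=\langle\, V \mid uv=vu \text{ for all adjacent } u,v\,\rangle .
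\]
Its \emph{Bestvina--Brady group} (BBG) $BB_\Gamma$ is the kernel of the homomorphism $A_\Gamma\to\zz$ that takes the value $1$ on every vertex. It is finitely generated exactly when $\Gamma$ is connected, and finitely presented exactly when the flag complex $\Delta_\Gamma$ is simply connected \cite{BB97}.

Every RAAG is a BBG, and it can be hard to tell the other BBGs apart from RAAGs. A basic example comes from the \emph{trefoil graph}, a triangle with a further triangle glued to each edge. Its BBG is CAT(0) and has only commutator relators, but Papadima and Suciu showed that it is not a RAAG \cite{PS07}. Chang and Ruffoni \cite{CR22} asked how closely a BBG can resemble a RAAG without being one. Using the Bieri--Neumann--Strebel invariant, they decided which BBGs are isomorphic to RAAGs when $\Delta_\Gamma$ is $2$-dimensional. They returned to the problem in \cite{CR26}, and proved in all dimensions that $BB_\Gamma$ is a RAAG when $\Gamma$ is \emph{dually chordal}. For a connected graph, this means that there is a spanning tree in which every maximal clique induces a subtree \cite{SB94}.

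The obstructions in \cite{PS07,CR22} are invariants of the isomorphism type. They leave open whether a BBG that is not a RAAG can be commensurable or quasi-isometric to one, or can at least share the cubical geometry of RAAGs. A very weak form of such a geometry is a \emph{coarse median} in the sense of Bowditch \cite{Bow13}. Hyperbolic groups, cocompactly cubulated groups, and mapping class groups all have one, and having one is invariant under quasi-isometry. Our first result says that among BBGs even this property singles out the RAAGs.

\begin{introtheorem}\label{thm:A}
For a connected graph $\Gamma$, the following are equivalent.
\begin{enumerate}
\item $\Gamma$ is dually chordal.
\item $BB_\Gamma$ is a RAAG.
\item $BB_\Gamma$ is quasi-isometric to a RAAG.
\item Some finite-index subgroup of $BB_\Gamma$ acts properly and cocompactly on a CAT(0) cube complex.
\item $BB_\Gamma$ is quasi-isometric to the $1$-skeleton of a CAT(0) cube complex.
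\item $BB_\Gamma$ is a hierarchically hyperbolic space.
\item $BB_\Gamma$ is coarse median.
\end{enumerate}
\end{introtheorem}

There is no restriction on the dimension of $\Delta_\Gamma$ or of the cube complexes. The coarse median in (7) is not required to be equivariant or to have finite rank. The implication $(1)\Rightarrow(2)$ is the result of \cite{CR26} quoted above, and the substance of the theorem is that (7) implies (1) and (2). Condition (1) can be tested in linear time \cite{BCD98}. Some BBGs were known to fail (7) because of their finiteness properties \cite{BB97} or their Dehn functions \cite{CGM25}, but these invariants do not distinguish the trefoil group from a RAAG.

Behind Theorem~\ref{thm:A} is a dichotomy for all finitely generated normal subgroups of RAAGs. We call a group \emph{compact special} if it is the fundamental group of a compact nonpositively curved cube complex that is special in the sense of Haglund and Wise \cite{HW08}.

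\begin{introtheorem}\label{thm:B}
A finitely generated normal subgroup of a RAAG is coarse median if and only if it is compact special.
\end{introtheorem}

In particular, within this class of groups, being compact special, being cocompactly cubulated, and being a hierarchically hyperbolic group are all the same property, and this property is invariant under quasi-isometry.

\subsection{The condition to be cubulated: adapted bases}
Theorem~\ref{thm:B} reduces to the case of the kernel of an epimorphism $\varphi\colon A_\Gamma\to\zz^m$, where the property can be read off the graph. Write $\varphi$ also for the induced linear map $\rr^V\to\rr^m$. For a clique $\rho\subseteq V$, put
\[
E_\rho=\rr^\rho\cap\ker\varphi\subseteq\rr^V .
\]
A basis of a vector space is \emph{adapted} to a family of subspaces if each member of the family is spanned by a subset of the basis. We say that $\varphi$ satisfies the \emph{basis condition} if, for every maximal clique $\sigma$, the space $E_\sigma$ has a basis adapted to the subspaces $E_{\sigma\cap\tau}$, where $\tau$ ranges over the maximal cliques.

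\begin{introtheorem}[Graphical criterion for a kernel to be cubulated]\label{thm:C}
Let $N$ be the kernel of an epimorphism $\varphi\colon A_\Gamma\to\zz^m$. The following are equivalent.
\begin{enumerate}
\item $N$ is finitely generated and coarse median.
\item $N$ is of type $FP_\infty$ and $\varphi$ satisfies the basis condition.
\item $N$ is compact special.
\end{enumerate}
\end{introtheorem}

Condition (2) can be checked by finitely many computations in homology and linear algebra; see Theorem~\ref{thm:MMV} and Remark~\ref{rem:check}. To obtain (3) from it, we cubulate a level set of $\varphi$ in the universal cover of the Salvetti complex.

\subsection{The condition not to be coarse median: essential flats}
An asymptotic cone of a coarse median group is a \emph{Lipschitz median space}, that is, a geodesic space with a median algebra structure whose ternary operation is Lipschitz. An \emph{$n$-flat} in such a space $X$ is the image $F$ of a bi-Lipschitz embedding of $\rr^n$, with $n\ge1$. We call $F$ \emph{essential} if, for every $p\in F$, a generator of $H_n(F,F\setminus p)$ has non-zero image in $H_n(X,X\setminus p)$.

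\begin{introtheorem}\label{thm:D}
Let $X$ be a Lipschitz median space, and let $f\colon\rr^n\to X$ be a bi-Lipschitz embedding whose image $F$ is essential. Let $\mathcal E$ be a family of linear subspaces of $\rr^n$. Suppose that for all $E\in\mathcal E$ and $v\in\rr^n$, the set $f(v+E)$ is the intersection of $F$ with an essential flat, of any dimension. Then $\rr^n$ has a basis adapted to $\mathcal E$.
\end{introtheorem}

The closest earlier result is due to Munro and Petyt \cite{MP24}. They obstruct coarse medians of rank $n$ by means of $n$-flats that branch along too many families of hyperplanes, which suffices for examples like the trefoil group. See also \cite{BBP26} for branching quasiflats in cube complexes. In a general BBG the offending flats need not have top dimension, and they may branch only in high codimension; see Example~\ref{ex:low}. Theorem~\ref{thm:D} covers these cases. It can be viewed as a non-equivariant counterpart of the cubical flat torus theorem of Wise and Woodhouse \cite{WW17}.

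Two ideas in its proof are borrowed. Covering a flat by a finite cube complex through a homological argument is Bowditch's method for flats of top dimension \cite{Bow18}. Replacing top dimension by a condition on local homology is the approach of Huang, Kleiner, and Stadler to Morse quasiflats \cite{HKS22}.

\subsection{Structure of the paper}
Notation and background on medians are in \S\ref{sec:prelim}. In \S\ref{sec:cubulated} we study the level set and cubulate it under condition (2) of Theorem~\ref{thm:C}. In \S\ref{sec:not} we prove Theorem~\ref{thm:D} and complete the proof of Theorem~\ref{thm:C}. Theorems~\ref{thm:A} and~\ref{thm:B} are deduced in \S\ref{sec:recognition}, which ends with examples.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and terminology}
Homology has integer coefficients, and acyclic spaces are non-empty. A \emph{clique} of $\Gamma$ is a possibly empty set of pairwise adjacent vertices. We write $\mathcal I$ for the set of intersections of non-empty collections of maximal cliques. For a clique $\sigma$, the subgroup $A_\sigma\cong\zz^\sigma$ of $A_\Gamma$ is generated by $\sigma$.

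Let $S_\Gamma$ be the Salvetti complex and $\widetilde S_\Gamma$ its universal cover. Abelianization extends to a map $\ab\colon\widetilde S_\Gamma\to\rr^V$ that is affine on cubes. A coset $gA_\sigma$ spans a \emph{standard flat} $g\rr^\sigma$ of \emph{type} $\sigma$, which $\ab$ maps isometrically onto a translate of $\rr^\sigma$. We use the following standard facts.
\begin{itemize}
\item Standard flats of types $\sigma$ and $\tau$ are either disjoint or meet in a standard flat of type $\sigma\cap\tau$.
\item A point interior to a cube whose edges are labelled by the clique $\delta$ lies in exactly one standard flat of type $\sigma$ if $\sigma\supseteq\delta$, and in none otherwise.
\item The set $\In(g)$ of vertices $v$ such that some reduced word for $g$ ends in $v^{\pm1}$ is a clique. Each coset $gA_\sigma$ has a unique shortest element, and this element is $g$ if and only if $\sigma\cap\In(g)=\varnothing$.
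\end{itemize}

\subsection{Median algebras}
A \emph{median algebra} $(X,\mu)$ can be defined as a subset of a power $\{0,1\}^J$ that is closed under the coordinatewise majority operation $\mu$; see \cite{Rol98,Bow13}. We always fix such coordinates. The \emph{hull} of a finite set or tuple $\mathbf x$, written $\hull(\mathbf x)$, consists of the points of $X$ that agree with $\mathbf x$ in every coordinate that is constant on $\mathbf x$.

Following \cite{SW17}, define iterated medians by
\[
\gate{x_0}{y}=x_0,\qquad \gate{x_0,\dots,x_k}{y}=\mu\big(\gate{x_0,\dots,x_{k-1}}{y},x_k,y\big).
\]
The point $\gate{\mathbf x}{y}$ agrees with $\mathbf x$ in the coordinates that are constant on $\mathbf x$, and with $y$ in all the others. So $\gate{\mathbf x}{\cdot}$ is a retraction onto $\hull(\mathbf x)$, and for every non-empty subtuple $\mathbf x'$ of $\mathbf x$ we have
\begin{equation}\label{eq:identities}
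\gate{\mathbf x}{\gate{\mathbf x'}{y}}=\gate{\mathbf x'}{y},\qquad \gate{x,\dots,x}{y}=x .
\end{equation}

Every finite subset of $X$ lies in a finite subalgebra $\Pi$, and $\Pi$ is the vertex set of a finite CAT(0) cube complex $\Upsilon(\Pi)$. The hyperplanes of $\Upsilon(\Pi)$ correspond to the non-trivial partitions of $\Pi$ induced by the coordinates. For $\mathbf x\subseteq\Pi$, the set $\Pi\cap\hull(\mathbf x)$ spans a convex, hence contractible, subcomplex.

\begin{lemma}\label{lem:hull}
In a Lipschitz median space, the hull of a tuple $\mathbf x=(x_0,\dots,x_k)$ is contractible. Its diameter is at most $C\diam\mathbf x$, where $C$ depends only on $k$ and the space.
\end{lemma}

\begin{proof}
For the bound, compare $\gate{\mathbf x}{y}$ with $\gate{x_0,\dots,x_0}{y}=x_0$. If $\gamma_i$ is a path from $x_i$ to $x_0$, then $(y,t)\mapsto\gate{\mathbf x}{\gate{\gamma_0(t),\dots,\gamma_k(t)}{y}}$ is a contraction.
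\end{proof}

\subsection{Coarse median groups}
A \emph{coarse median} on a geodesic space $Y$ is a map $\mu\colon Y^3\to Y$ for which there are a constant $\kappa$ and a function $h$ with the following properties.
\begin{itemize}
\item $d(\mu(a,b,c),\mu(a',b',c'))\le\kappa\big(d(a,a')+d(b,b')+d(c,c')\big)+h(0)$.
\item For each $P\subseteq Y$ with at most $p$ points, there are a finite median algebra $\Pi$ and maps $\pi\colon P\to\Pi$ and $\lambda\colon\Pi\to Y$ such that $\lambda$ preserves medians up to an error $h(p)$ and $\lambda\pi$ moves points by at most $h(p)$.
\end{itemize}
A finitely generated group is \emph{coarse median} if its Cayley graph has a coarse median. By \cite[\S\S8--9]{Bow13}, this property is invariant under quasi-isometry, and every asymptotic cone of a geodesic space with a coarse median is a Lipschitz median space.

The two axioms imply that any identity valid in all median algebras holds in $Y$ up to an error that depends only on the identity, $\kappa$, and $h$; see \cite{NWZ19}. We will apply this to \eqref{eq:identities}.

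\section{Kernels that are cubulated}\label{sec:cubulated}

Throughout this section, $N$ is the kernel of an epimorphism $\varphi\colon A_\Gamma\to\zz^m$.

\subsection{The level set}\label{sec:level}
Call a clique $\sigma$ \emph{spanning} if $\varphi(\rr^\sigma)=\rr^m$. Choose $t\in\qq^m$ outside $\zz^m+\varphi(\rr^\rho)$ for every non-spanning clique $\rho$. This is possible because the $\varphi(\rr^\rho)$ are finitely many proper rational subspaces. Put
\[
Z=(\varphi\circ\ab)^{-1}(t)\subseteq\widetilde S_\Gamma .
\]
The intersections of $Z$ with the cubes make it a polyhedral complex, on which $N$ acts freely and cocompactly. The set $Z\cap g\rr^\sigma$ is an affine space with direction $E_\sigma$ if $\sigma$ is spanning, and it is empty otherwise.

The next statement combines the Bieri--Renz theorem \cite{BR88} with the computation of the $\Sigma$-invariants of RAAGs by Meier, Meinert, and VanWyk \cite{MMV98}, in the form given in \cite{BG99}.

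\begin{theorem}\label{thm:MMV}
The group $N$ is of type $FP_\infty$ if and only if the following holds. For every non-zero character $\chi\colon A_\Gamma\to\rr$ vanishing on $N$, and every clique $\rho$ on which $\chi$ vanishes, the vertices $v$ that are adjacent to all of $\rho$ and have $\chi(v)\ne0$ span an acyclic subcomplex of $\Delta_\Gamma$.
\end{theorem}

\begin{proposition}\label{prop:acyclic}
If $N$ is of type $FP_\infty$, then every maximal clique is spanning and $Z$ is acyclic.
\end{proposition}

\begin{proof}
We identify posets with their order complexes. For a clique $\rho$, let $P_\rho$ be the poset of spanning cliques that contain $\rho$. We first show that $P_\rho$ is acyclic. In particular it is non-empty, which gives the first assertion.

If $\rho$ is spanning, then $P_\rho$ is a cone. Otherwise, for a proper subspace $W\subset\rr^m$ containing $\varphi(\rho)$, let $U_W$ be the poset of cliques $\sigma\supseteq\rho$ with $\varphi(\sigma)\not\subseteq W$. The order-preserving map
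\[
\sigma\mapsto\rho\cup\{v\in\sigma\mid\varphi(v)\notin W\}
\]
is a deformation retraction of $U_W$. Its image is the face poset of the complex in Theorem~\ref{thm:MMV}, for $\chi$ the composition of $\varphi$ with a generic functional vanishing on $W$. So $U_W$ is acyclic.

The posets $U_W$ are closed upwards, so $U_W\cup U_{W'}=U_{W\cap W'}$ as complexes. Thus
\[
(U_{W_1}\cap\dots\cap U_{W_{k-1}})\cup U_{W_k}=U_{W_1\cap W_k}\cap\dots\cap U_{W_{k-1}\cap W_k}.
\]
By Mayer--Vietoris and induction on $k$, every finite intersection of the $U_W$ is acyclic. The poset $P_\rho$ is such an intersection: let $W$ run over the subspaces $\varphi(\rr^\sigma)$ with $\sigma\supseteq\rho$ non-spanning.

The subcomplexes $Z\cap g\rr^\sigma$ with $\sigma$ spanning are contractible, cover $Z$, and form a family closed under non-empty intersections. By the nerve theorem \cite{Bjo95}, $Z$ is homotopy equivalent to the poset $\mathcal P$ of cosets $gA_\sigma$ with $\sigma$ spanning. We assemble $\mathcal P$ from chambers, as for the Davis complex \cite{Dav08}. It is the union of the acyclic subcomplexes $gP_\varnothing=\{gA_\sigma\mid\sigma\in P_\varnothing\}$. Enumerate the elements $g\in A_\Gamma$ by non-decreasing word length. A simplex of $gP_\varnothing$ with smallest vertex $gA_\sigma$ lies in an earlier chamber if and only if $g$ is not the shortest element of $gA_\sigma$. So for $g\ne1$, the chamber $gP_\varnothing$ meets the union of the earlier ones in
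\[
\bigcup_{v\in\In(g)}gP_{\{v\}} .
\]
Since $\In(g)$ is a non-empty clique, every intersection of members of this union has the form $gP_\rho$. Hence the union is acyclic. By Mayer--Vietoris and induction, $\mathcal P$ is acyclic.
\end{proof}

\subsection{Adapted bases}
The basis condition concerns one maximal clique at a time, but the bases can be chosen coherently. For $\rho\in\mathcal I$, let $E_\rho^-$ be the sum of the $E_{\rho'}$ with $\rho'\in\mathcal I$ and $\rho'\subsetneq\rho$. Choose a set $B_\rho\subseteq E_\rho\cap\zz^V$ that projects bijectively to a basis of $E_\rho/E_\rho^-$, and put $B=\bigcup_{\rho\in\mathcal I}B_\rho$.

\begin{lemma}\label{lem:basis}
If $\varphi$ satisfies the basis condition, then for any such choice, $B\cap E_\rho$ is a basis of $E_\rho$ for every $\rho\in\mathcal I$.
\end{lemma}

\begin{proof}
If $b\in B_{\rho'}$ lies in $E_\rho$, then it lies in $E_{\rho\cap\rho'}$, and this forces $\rho'\subseteq\rho$. So $B\cap E_\rho$ is the disjoint union of the $B_{\rho'}$ with $\rho'\subseteq\rho$. It spans $E_\rho$ by induction on $|\rho|$, and it remains to count its elements.

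Take a maximal clique $\sigma\supseteq\rho$ and a basis of $E_\sigma$ as in the basis condition. Every $\rho'\in\mathcal I$ contained in $\sigma$ is an intersection of cliques $\sigma\cap\tau$, so $E_{\rho'}$ is spanned by part of this basis. For each basis vector $e$ there is a smallest $\rho(e)\in\mathcal I$ with $e\in E_{\rho(e)}$. The space $E_{\rho'}$ is spanned by the $e$ with $\rho(e)\subseteq\rho'$, and $E_{\rho'}^-$ by those with $\rho(e)\subsetneq\rho'$. Therefore $|B_{\rho'}|$ is the number of $e$ with $\rho(e)=\rho'$. Summing over $\rho'\subseteq\rho$ gives $|B\cap E_\rho|=\dim E_\rho$.
\end{proof}

\begin{remark}\label{rem:check}
The converse of Lemma~\ref{lem:basis} is clear. So the basis condition holds if and only if $\sum_{\rho\subseteq\sigma}\dim(E_\rho/E_\rho^-)=\dim E_\sigma$ for every maximal clique $\sigma$, where $\rho$ runs over $\mathcal I$.
\end{remark}

\subsection{Cubulating the level set}

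\begin{proposition}\label{prop:special}
If $N$ is of type $FP_\infty$ and $\varphi$ satisfies the basis condition, then $N$ is compact special.
\end{proposition}

\begin{proof}
Let $B$ be as in Lemma~\ref{lem:basis}. Let $\Lambda$ be the graph with vertex set $B$ in which $b$ and $b'$ are adjacent when $\supp b\cup\supp b'$ is a clique.

The complex $Z$ is the union of the affine spaces $Z\cap g\rr^\sigma$ with $\sigma$ maximal; call them \emph{sheets}. Since $t$ is rational, the images under $\ab$ of the vertices of $Z$ have bounded denominators. So there is an integer $k\ge1$ such that any two vertices of $Z$ in a sheet of type $\sigma$ differ by an element of the lattice with basis $\frac1k(B\cap E_\sigma)$. Tile each sheet by the translates of the parallelepiped on this basis, placed so that the vertices of $Z$ are corners of the tiling.

Suppose that sheets of types $\sigma$ and $\tau$ intersect. Their intersection contains a vertex of $Z$ and has direction $E_{\sigma\cap\tau}$, for which $B\cap E_{\sigma\cap\tau}$ is a basis. Hence it is a common subcomplex of the two tilings. So the tilings make $Z$ into a cube complex whose edges are oriented and labelled by $B$. The group $N$ preserves this structure, and we obtain a combinatorial map $Z/N\to S_\Lambda$.

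We claim that this map is a local isometry. Let $z$ be a vertex of the new cube complex, and let $\delta$ be the clique labelling the cube of $\widetilde S_\Gamma$ that has $z$ in its interior. There is exactly one sheet through $z$ for each maximal clique containing $\delta$, and there are no others. So an edge leaves $z$ in the direction $\pm b$ if and only if $\delta\cup\supp b$ is a clique. This edge is unique, since it lies in the standard flat of type $\delta\cup\supp b$ through $z$. A set of such edges with distinct labels $b_1,\dots,b_j$ spans a cube if and only if $\delta\cup\supp b_1\cup\dots\cup\supp b_j$ is a clique. This happens if and only if the $b_i$ are pairwise adjacent in $\Lambda$. Thus the link of $z$ maps isomorphically onto a full subcomplex of the link of the vertex of $S_\Lambda$, as claimed.

It follows that $Z/N$ is a compact, nonpositively curved, special cube complex, and that $\pi_1(Z/N)$ embeds in $A_\Lambda$ \cite{HW08}. By Proposition~\ref{prop:acyclic}, $Z$ is connected and the subgroup $\pi_1(Z)$ is perfect. RAAGs are residually nilpotent \cite{DK92}, so $\pi_1(Z)$ is trivial and $\pi_1(Z/N)\cong N$.
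\end{proof}

\section{Kernels that are not coarse median}\label{sec:not}

In \S\ref{sec:realization} and \S\ref{sec:flats} we work in a Lipschitz median space $X\subseteq\{0,1\}^J$ and prove Theorem~\ref{thm:D}. The rest of the section produces essential flats in asymptotic cones of kernels.

\subsection{Cube complexes inside a Lipschitz median space}\label{sec:realization}
Let $\Pi\subseteq X$ be a finite subalgebra. For a hyperplane $w$ of $\Upsilon(\Pi)$, let $J_w\subseteq J$ be the set of coordinates that induce $w$. The sets $J_w$ are pairwise disjoint, and all remaining coordinates are constant on $\Pi$. Fix an edge dual to $w$, with endpoints $a_w$ and $b_w$, and put
\[
I_w=\hull(a_w,b_w),\qquad \pi_w=\mu(a_w,b_w,\cdot)\colon X\to I_w .
\]
The map $\pi_w$ is a Lipschitz retraction. The point $\pi_w(x)$ agrees with $x$ on $J_w$ and with $a_w$ elsewhere.

\begin{lemma}\label{lem:box}
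Let $Q$ be a cube of $\Upsilon(\Pi)$, crossed by the hyperplanes $w_1,\dots,w_k$. Then
\[
(\pi_{w_1},\dots,\pi_{w_k})\colon\hull(Q)\to I_{w_1}\times\dots\times I_{w_k}
\]
is a bi-Lipschitz bijection. Every other $\pi_w$ is constant on $\hull(Q)$, with value $a_w$ or $b_w$.
\end{lemma}

\begin{proof}
The coordinates that vary on the vertices of $Q$ are those in $J_{w_1}\cup\dots\cup J_{w_k}$. This gives injectivity and the last assertion. Let $q$ and $\bar q$ be opposite vertices of $Q$, and let $q_i$ be the neighbor of $q$ across $w_i$. For $x_i\in I_{w_i}$, the point $y_i=\mu(q,q_i,x_i)$ agrees with $x_i$ on $J_{w_i}$ and with $q$ elsewhere. If $y$ and $y'$ lie in $\hull(Q)$, then $\mu(\bar q,y,y')$ differs from $q$ exactly in the coordinates where $y$ or $y'$ does. So combining $y_1,\dots,y_k$ by this operation defines a Lipschitz inverse.
\end{proof}

Since $X$ is geodesic and $\pi_w$ is a Lipschitz retraction, $a_w$ and $b_w$ are joined by a rectifiable arc in $I_w$. Choose such an arc $\gamma_w\colon[0,1]\to I_w$ for each $w$. A point $y\in\Upsilon(\Pi)$ is determined by its cubical coordinates $y_w\in[0,1]$, normalized to be $0$ at $a_w$ and $1$ at $b_w$. If $y$ lies in a cube $Q$, let $\iota(y)$ be the unique point of $\hull(Q)$ with
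\[
\pi_w(\iota(y))=\gamma_w(y_w)\quad\text{for all }w .
\]
By Lemma~\ref{lem:box}, this defines a continuous injection $\iota\colon\Upsilon(\Pi)\to X$ that is the identity on $\Pi$. It is an embedding because $\Upsilon(\Pi)$ is compact. We call $\iota$ a \emph{realization} of $\Pi$. It depends on the choice of arcs, and we will make use of this freedom.

\subsection{Essential flats}\label{sec:flats}

\begin{lemma}\label{lem:cover}
Let $K$ be a compact subset of an essential $n$-flat $F$. There is a finite set $P\subseteq X$ with the following property. For every finite subalgebra $\Pi\supseteq P$ and every realization $\iota$ of $\Pi$, the set $K$ lies in the image of the $n$-skeleton of $\Upsilon(\Pi)$.
\end{lemma}

\begin{proof}
Let $f\colon\rr^n\to F$ be bi-Lipschitz, and let $D\subseteq\rr^n$ be an $n$-simplex with $f^{-1}(K)$ in its interior. Triangulate $D$ with mesh $\varepsilon$, to be specified below, and let $P$ be the image of the vertex set under $f$.

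Let $\Pi$ and $\iota$ be given. For a simplex $s$ of the triangulation, let $\mathbf x_s$ be the image of its vertex set, and let $\Upsilon_s$ be the contractible subcomplex spanned by $\Pi\cap\hull(\mathbf x_s)$. Then $\iota(\Upsilon_s)\subseteq\hull(\mathbf x_s)$. By induction over the skeleta, there is a cellular map $g\colon D\to\Upsilon(\Pi)$ that agrees with $f$ on the vertices and satisfies $g(s)\subseteq\Upsilon_s$ for all $s$.

Next we connect $\iota g$ to $f$. Extend the triangulation of $D\times\{1\}$ to a locally finite triangulation of $D\times(0,1]$. Do this so that the projections of the simplices to $D$ have diameter at most $\varepsilon$, and so that these diameters tend to zero towards $D\times\{0\}$. Send each vertex $(v,r)$ to $f(v)$, and use $\iota g$ on $D\times\{1\}$. By Lemma~\ref{lem:hull}, this extends over $D\times(0,1]$ so that each simplex maps into the hull of the images of its vertices. The diameter bound in that lemma shows that the map extends continuously by $f$ on $D\times\{0\}$. It also shows that the resulting homotopy moves points by at most $C\varepsilon$, where $C$ depends only on $X$ and $f$.

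Take $\varepsilon$ with $C\varepsilon<d(K,f(\partial D))$. For $p\in K$, the homotopy keeps $\partial D$ away from $p$. So $\iota g$ and $f|_D$ represent the same class in $H_n(X,X\setminus p)$. This class is non-zero because $F$ is essential. Therefore $p\in\iota g(D)$.
\end{proof}

The next lemma uses the coordinates of a cube as a chart on part of the flat.

\begin{lemma}\label{lem:chart}
Let $f\colon\rr^n\to X$ be a bi-Lipschitz embedding with essential image. There are a non-empty open set $O\subseteq\rr^n$, a finite subalgebra $\Pi_0$, distinct hyperplanes $w_1,\dots,w_n$ of $\Upsilon(\Pi_0)$, and a bi-Lipschitz embedding $\psi=(\psi_1,\dots,\psi_n)\colon O\to\rr^n$ such that each $\psi_i$ factors through $\pi_{w_i}\circ f$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:cover} to the image $K$ of a closed ball. Take a finite subalgebra $\Pi_0\supseteq P$ and a realization $\iota$. No non-empty open subset of $\rr^n$ embeds in a finite complex of dimension $n-1$. So some open subset $O$ of the ball is mapped by $\iota^{-1}f$ into an open $n$-cube. Let $w_1,\dots,w_n$ be the hyperplanes crossing this cube. By invariance of domain we may shrink $O$ so that its image is a product of open intervals. Then $\alpha_i=\pi_{w_i}f(O)$ is an open subarc of $\gamma_{w_i}$.

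The set $K$ lies in the image of \emph{every} realization of $\Pi_0$. Hence $\alpha_i$ lies in every rectifiable arc from $a_{w_i}$ to $b_{w_i}$ in $I_{w_i}$. Let $x,y\in\alpha_i$. Projecting a geodesic of $X$ gives a path $\beta$ from $x$ to $y$ in $I_{w_i}$ of length at most $L\,d(x,y)$, where $L$ is a Lipschitz constant for $\pi_{w_i}$. Replace the part of $\gamma_{w_i}$ between $x$ and $y$ by $\beta$. The new path contains a rectifiable arc from $a_{w_i}$ to $b_{w_i}$, so it contains $\alpha_i$. Thus $\beta$ covers the part of $\alpha_i$ between $x$ and $y$, which therefore has length at most $L\,d(x,y)$.

This shows that an arc length coordinate $\ell_i\colon\alpha_i\to\rr$ is bi-Lipschitz. Put $\psi_i=\ell_i\circ\pi_{w_i}\circ f$. The map $\psi$ is bi-Lipschitz by Lemma~\ref{lem:box}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
Take $O$, $\Pi_0$, $w_i$, and $\psi$ from Lemma~\ref{lem:chart}. By Rademacher's theorem, $\psi$ is differentiable at some $v\in O$. The derivative $T$ is invertible, because $\psi$ is bi-Lipschitz. We show that the preimage under $T$ of the standard basis is adapted to $\mathcal E$.

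Let $E\in\mathcal E$ have dimension $j$, and put $p=f(v)$. Let $F'$ be an essential $n'$-flat with $F\cap F'=f(v+E)$. Let $U$ be an open ball in $X$ around $p$. Lemma~\ref{lem:cover} gives a finite subalgebra $\Pi\supseteq\Pi_0$ and a realization, through which we regard $\Upsilon=\Upsilon(\Pi)$ as a subset of $X$, such that
\[
F\cap U\subseteq\Upsilon^{(n)},\qquad F'\cap U\subseteq\Upsilon^{(n')} .
\]
Let $\Omega$ be the set of points of $\Upsilon$ whose cubical coordinates all differ from those of $p$ by less than $\varepsilon$. For small $\varepsilon$, the set $\Omega$ lies in $U$, and it only meets open cubes that have $p$ in their closure. It meets each of them in a connected set. Note that $F\cap\Omega$ is open in $F$, and that $F'\cap\Omega$ is open in $F'$.

We claim that $F\cap\Omega$ is the intersection of $\Omega$ with a subcomplex. Let $c$ be an open $n$-cube. The set $F\cap c\cap\Omega$ is closed in $c\cap\Omega$, since flats are closed. It is also open there, by invariance of domain, since $c$ is open in $\Upsilon^{(n)}$. So it is empty or all of $c\cap\Omega$. For dimension reasons, the union of these sets is dense in $F\cap\Omega$. The claim follows, with the subcomplex formed by the closures of the cubes $c$ for which the set is non-empty. The same argument applies to $F'$.

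Consequently $f(v+E)\cap\Omega$ is also the intersection of $\Omega$ with a subcomplex. Since $f(v+E)$ is a $j$-manifold, the open cubes of this subcomplex that meet $\Omega$ have dimension at most $j$. So a neighborhood of $p$ in $f(v+E)$ is covered by closed cubes of $\Upsilon$ that contain $p$ and have dimension at most $j$.

Let $Q$ be one of these cubes. If $w$ is a hyperplane of $\Upsilon$, then all coordinates in $J_w$ induce the same partition of $\Pi_0$. So $J_w$ meets at most one of $J_{w_1},\dots,J_{w_n}$. It follows that at most $j$ of the maps $\pi_{w_1},\dots,\pi_{w_n}$ are non-constant on $\hull(Q)$. Hence, for small $u\in E$, the vector $\psi(v+u)-\psi(v)$ has at most $j$ non-zero entries. Passing to the derivative, the same is true of $T(u)$ for all $u\in E$. So the $j$-dimensional subspace $T(E)$ lies in the union of the $j$-dimensional coordinate subspaces, and it must be one of them.
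\end{proof}

\subsection{Filling cycles in a coarse median group}
To find essential flats we need to fill cycles within a distance that is linear in their diameter. Riley \cite{Ril03} derives such bounds from the connectivity of asymptotic cones. Iterated medians give a direct argument.

\begin{lemma}\label{lem:filling}
Let $G$ be a coarse median group.
\begin{enumerate}
\item $G$ is of type $FP_\infty$.
\item Let $G$ act freely and cocompactly on an acyclic polyhedral complex $Z$ with an invariant length metric. For each $k$ there is $C$ such that every inclusion of balls $B(z,R)\subseteq B(z,CR+C)$ is zero on $\widetilde H_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\mu$ maps $G^3$ to $G$. Let $C_k(G)$ be the free abelian group on the tuples $\mathbf x=(x_0,\dots,x_k)\in G^{k+1}$, with the usual boundary map. An \emph{$r$-chain} is a chain whose tuples have diameter at most $r$. Cycles of degree zero are taken to be reduced.

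We construct a chain map $\Sigma\colon C_*(G)\to C_*(G)$, equal to the identity in degree zero, and constants $r_k$ with the following property. For each $\mathbf x\in G^{k+1}$, the chain $\Sigma\mathbf x$ is an $r_k$-chain, and each of its vertices $y$ satisfies
\begin{equation}\label{eq:nearhull}
d(y,\gate{\mathbf x}{y})\le r_k .
\end{equation}
Suppose that $\Sigma$ is defined in degrees less than $k$, and let $\mathbf x\in G^{k+1}$. In this paragraph and the next, ``bounded'' means bounded independently of $\mathbf x$. The cycle $c=\Sigma\partial\mathbf x$ has tuples of bounded diameter. By induction and the coarse form of \eqref{eq:identities}, the map $\gate{\mathbf x}{\cdot}$ moves its vertices by a bounded amount.

Choose edge paths $\gamma_i$ from $x_i$ to $x_0$, each extended to be eventually constant. For $l=0,1,2,\dots$ put
\[
f_l(y)=\gate{\mathbf x}{\gate{\gamma_0(l),\dots,\gamma_k(l)}{y}} .
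\]
These maps are coarsely Lipschitz with bounded constants, and $f_l$ is boundedly close to $f_{l+1}$. On the vertices of $c$, the map $f_0$ is boundedly close to the identity. For large $l$, the map $f_l$ is boundedly close to the constant map $x_0$. Add up the prism operators between the consecutive maps in the sequence $\mathrm{id},f_0,f_1,\dots,x_0$, and fill the constant cycle at the end. This gives a chain $\Sigma\mathbf x$ with boundary $c$ and with tuples of bounded diameter. Its vertices are vertices of $c$, points $f_l(y)$, and $x_0$. By \eqref{eq:identities}, all of them satisfy \eqref{eq:nearhull} for a suitable $r_k$. This completes the construction.

As in Lemma~\ref{lem:hull}, the point $\gate{\mathbf x}{y}$ lies within $C\diam\mathbf x+C$ of $x_0$, where $C$ depends only on $k$. By \eqref{eq:nearhull}, a bound of the same form holds for the vertices of $\Sigma\mathbf x$. Write $x*b$ for the cone from $x$ over a chain $b$. The formula $H\mathbf x=x_0*(\mathbf x-\Sigma\mathbf x-H\partial\mathbf x)$ defines a chain homotopy between the identity and $\Sigma$, and the vertices of $H\mathbf x$ obey a bound of the same form too. If $c$ is an $r$-cycle of degree $k$ in the ball $B(x,R)$, then
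\[
c=\partial\big(Hc+\Sigma(x*c)\big).
\]
So $c$ bounds an $r'$-chain in $B(x,C'R+C')$, where $r'$ and $C'$ depend only on $r$ and $k$. Part (1) now follows from Brown's criterion \cite{Bro87}.

For (2), the cellular chain complex $C_*(Z)$ and $C_*(G)$ are both free resolutions of $\zz$ over $\zz G$. So there are equivariant chain maps $\alpha\colon C_*(Z)\to C_*(G)$ and $\beta\colon C_*(G)\to C_*(Z)$, and an equivariant chain homotopy $H'$ between the identity and $\beta\alpha$. In each degree there are finitely many orbits of cells, and finitely many orbits of tuples of diameter at most $r'$. Hence, if we identify $G$ with an orbit in $Z$, these maps displace the supports of such cells and tuples by a bounded amount. Given a cellular cycle $c$ in a ball of radius $R$, write $\alpha c=\partial b$ with $b$ as in the previous paragraph. Then $c=\partial(\beta b+H'c)$, and this filling lies in a concentric ball of radius linear in $R$. Every ball lies in a subcomplex contained in a boundedly larger ball, so the same holds for singular cycles.
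\end{proof}

\subsection{Flats in the asymptotic cone of a kernel}
Let $N$ be the kernel of an epimorphism $\varphi\colon A_\Gamma\to\zz^m$, and assume that $N$ is finitely generated and coarse median. By Lemma~\ref{lem:filling} and Proposition~\ref{prop:acyclic}, the level set $Z$ from \S\ref{sec:level} is acyclic and every maximal clique is spanning. Give $Z$ the length metric induced from $\widetilde S_\Gamma$. It is quasi-isometric to $N$, so it has a coarse median. Fix a basepoint, a non-principal ultrafilter, and scaling factors $R_i\to\infty$. The resulting asymptotic cone $X$ of $Z$ is a Lipschitz median space.

For a maximal clique $\sigma$, put $Z_\sigma=Z\cap\rr^\sigma$ and fix $z_\sigma\in Z_\sigma$. The map $\ab\colon Z\to\rr^V$ is $1$-Lipschitz and is isometric on $Z_\sigma$, so $Z_\sigma$ is isometrically embedded in $Z$. If $g_i\in N$ have word length $O(R_i)$, then
\begin{equation}\label{eq:limit}
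f(u)=\lim_i\,g_i(z_\sigma+R_iu)
\end{equation}
defines an isometric embedding $f\colon E_\sigma\to X$.

\begin{proposition}\label{prop:essential}
If $n=\dim E_\sigma\ge1$, then the image $F$ of \eqref{eq:limit} is an essential flat.
\end{proposition}

\begin{proof}
First, $Z_\sigma$ is a neighborhood in $Z$ of each point of a dense subset of $Z_\sigma$. Indeed, a point of $\rr^\sigma$ with no integer coordinate is interior to a maximal cube of $\widetilde S_\Gamma$. Such points are dense in $Z_\sigma$ unless some coordinate $v\in\sigma$ is a constant integer on $Z_\sigma$. In that case $Z_\sigma$ would lie in a standard flat of type $\sigma\setminus\{v\}$. But $Z$ meets such a flat in the empty set or in an affine space of dimension $n-1$.

Suppose that a generator of $H_n(F,F\setminus p)$ vanishes in $H_n(X,X\setminus p)$, where $p=f(u)$. Take an affine $n$-simplex $D\subseteq E_\sigma$ with $u$ in its interior. There is a singular $n$-chain $c$ in $X\setminus p$ with $\partial c=\partial(f|_D)$. Let $\eta>0$ be the distance from $p$ to its support. Given $\varepsilon>0$, subdivide $c$ and $D$ barycentrically until all their simplices have diameter less than $\varepsilon$.

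Replace each singular simplex by the tuple of its vertices. Represent each of the finitely many vertices by a sequence in $Z$, using \eqref{eq:limit} for those that come from $D$. For almost all $i$, this gives chains $D_i$ and $c_i$ of tuples in $Z$ with $\partial D_i=\partial c_i$. Their tuples have diameter less than $\varepsilon R_i$. The vertices of $c_i$ are at distance more than $\eta R_i/2$ from $p_i=g_i(z_\sigma+R_iu)$.

We turn these into singular chains in $Z$ by a chain map $\Theta$, defined by induction on the degree. A tuple contained in $g_iZ_\sigma$ is sent to the affine simplex that it spans there. Any other tuple $\mathbf x$ is sent to a filling of $\Theta\partial\mathbf x$ given by Lemma~\ref{lem:filling}(2). In degrees at most $n$, the chain $\Theta\mathbf x$ lies within $C\diam\mathbf x+C$ of the first vertex of $\mathbf x$. The constant $C$ is independent of $\varepsilon$ and $i$, so we may assume that $C\varepsilon<\eta/4$.

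Choose $q_i\in g_iZ_\sigma$ within distance $1$ of $p_i$ such that $g_iZ_\sigma$ is a neighborhood of $q_i$ in $Z$. For almost all $i$, the chain $\Theta c_i$ misses $q_i$. The cycle $\Theta D_i-\Theta c_i$ is a boundary because $Z$ is acyclic. So $\Theta D_i$ represents zero in
\[
H_n(Z,Z\setminus q_i)\cong H_n(g_iZ_\sigma,g_iZ_\sigma\setminus q_i)\cong\zz .
\]
However, $\Theta D_i$ is a subdivided affine simplex of $g_iZ_\sigma$ with $q_i$ in its interior, so it represents a generator. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The implication $(2)\Rightarrow(3)$ is Proposition~\ref{prop:special}. The implication $(3)\Rightarrow(1)$ holds because the $1$-skeleton of a CAT(0) cube complex is a median graph.

Assume (1). Then $N$ is of type $FP_\infty$ by Lemma~\ref{lem:filling}. Let $\sigma$ be a maximal clique with $E_\sigma\ne0$. Define $f\colon E_\sigma\to X$ by \eqref{eq:limit} with all $g_i=1$, and let $F$ be its image. Let $\tau$ be a maximal clique with $E_{\sigma\cap\tau}\ne0$, and let $v\in E_\sigma$. For any clique $\rho$, the group $N\cap A_\rho$ is a lattice in $E_\rho$. So we can choose $g_i\in N\cap A_\sigma$ at bounded distance from $R_iv$. Define $f'\colon E_\tau\to X$ by \eqref{eq:limit} with these $g_i$, and let $F'$ be its image. Both $F$ and $F'$ are essential by Proposition~\ref{prop:essential}.

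We check that $F\cap F'=f(v+E_{\sigma\cap\tau})$. For $u\in E_{\sigma\cap\tau}$, choose $h_i\in N\cap A_{\sigma\cap\tau}$ at bounded distance from $R_iu$. Then
\[
f'(u)=\lim_i g_ih_iz_\tau=\lim_i g_ih_iz_\sigma=f(v+u).
\]
Conversely, $\ab$ induces a map $X\to\rr^V$ that sends $f(u)$ to $u$ and $f'(u')$ to $v+u'$. So $f(u)=f'(u')$ implies that $u-v\in E_\sigma\cap E_\tau=E_{\sigma\cap\tau}$.

By Theorem~\ref{thm:D}, the space $E_\sigma$ has a basis adapted to the subspaces $E_{\sigma\cap\tau}$. So $\varphi$ satisfies the basis condition.
\end{proof}

\section{The recognition problem up to quasi-isometry}\label{sec:recognition}

\subsection{Bestvina--Brady groups}
When $\Delta_\Gamma$ is simply connected, $BB_\Gamma$ has the following presentation, due to Dicks and Leary \cite{DL99}. The generators are the oriented edges, the edge from $u$ to $v$ representing $vu^{-1}$. Reversing an edge gives its inverse, and each cyclically oriented triangle $(e,e',e'')$ gives the relations $ee'e''=e''e'e=1$. The next lemma is a variation on the arguments in \cite{CR22,CR26}. Note that $B$ is not assumed to be a tree.

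\begin{lemma}\label{lem:raag}
Let $\Delta_\Gamma$ be simply connected. Let $B$ be a set of edges such that, for each non-empty $\rho\in\mathcal I$, the edges of $B$ with both ends in $\rho$ form a spanning tree of $\rho$. Then $BB_\Gamma$ is a RAAG, and $B$ is a spanning tree of $\Gamma$.
\end{lemma}

\begin{proof}
Orient the edges of $B$. Let $\Lambda$ be the graph with vertex set $B$ in which two edges are adjacent when they lie in a common clique. Adjacent elements commute in $BB_\Gamma$, so there is a natural homomorphism $A_\Lambda\to BB_\Gamma$.

An oriented edge $e$ of $\Gamma$ lies in a maximal clique, inside which its endpoints are joined by a unique reduced path in $B$. This path does not depend on the clique, by the hypothesis applied to the intersection of two maximal cliques. Send $e$ to the element of $A_\Lambda$ read along the path. Each triangle lies in a maximal clique, whose edges in $B$ form a tree and commute in $A_\Lambda$. So the Dicks--Leary relations are respected, and we get a homomorphism $BB_\Gamma\to A_\Lambda$. The two homomorphisms are inverse to each other on generators.

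The abelianization of $BB_\Gamma$ has rank $|V|-1$ \cite{PS07}, so $|B|=|V|-1$. The edges of $B$ connect all the vertices of $\Gamma$, so they form a spanning tree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Assume (1), and let $T$ be a spanning tree in which every maximal clique induces a subtree. Then so does every non-empty member of $\mathcal I$. Each edge of $\Gamma$ is homotopic within a simplex to a path in $T$, so $\Delta_\Gamma$ is simply connected. Lemma~\ref{lem:raag} gives (2).

Condition (2) clearly implies (3), (4), and (5), and it implies (6) by \cite{BHS17}. Each of (3), (4), and (5) makes $BB_\Gamma$ quasi-isometric to a median graph, and so implies (7). Condition (6) implies (7) by \cite[Theorem 7.3]{BHS19}.

Assume (7), and let $\varphi\colon A_\Gamma\to\zz$ be the homomorphism that defines $BB_\Gamma$. By Theorem~\ref{thm:C}, $\varphi$ satisfies the basis condition and $BB_\Gamma$ is finitely presented. So $\Delta_\Gamma$ is simply connected \cite{BB97}. The space $E_\rho$ is spanned by the vectors $v-u$ with $u,v\in\rho$. Hence the set $B$ in Lemma~\ref{lem:basis} can be chosen to consist of such vectors, which we view as edges of $\Gamma$. A set of edges is a basis of $E_\rho$ exactly when it is a spanning tree of $\rho$. By Lemma~\ref{lem:raag}, $B$ is a spanning tree of $\Gamma$. Every maximal clique induces a subtree of it, so (1) holds.
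\end{proof}

\subsection{Normal subgroups}
A subgroup of a RAAG is \emph{full} if it meets each directly indecomposable factor non-trivially. Casals-Ruiz and Lopez de Gamiz Zearra \cite{CL22} proved that the quotient of a RAAG by a finitely generated full normal subgroup has a finite normal subgroup with abelian quotient. So a finitely generated full normal subgroup has finite index in the kernel of an epimorphism onto some $\zz^m$.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Compact special groups are coarse median. For the converse, let $N$ be a coarse median normal subgroup of $A_\Gamma$. Write $A_\Gamma=\zz^k\times A_1\times\dots\times A_l$, where the $A_i$ are non-cyclic, directly indecomposable RAAGs. They have trivial center. If $N\cap A_i$ is trivial, then $N$ commutes with $A_i$ and so projects trivially to it. We may discard such factors. Then the projection $N'$ of $N$ to $A'=A_1\times\dots\times A_l$ is a finitely generated full normal subgroup. It has finite index in the kernel $K'$ of an epimorphism $A'\to\zz^m$.

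Let $S$ be the smallest direct summand of $\zz^k$ that contains $N\cap\zz^k$, and choose a retraction $\zz^k\to S$. The induced map $N\to S\times N'$ is injective. Its image has finite index, since it contains $N\cap\zz^k$ and surjects onto $N'$. Thus $N$ is isomorphic to a finite-index subgroup of $S\times K'$, which is the kernel of an epimorphism from the RAAG $S\times A'$ onto $\zz^m$. This kernel is quasi-isometric to $N$, so it is compact special by Theorem~\ref{thm:C}. Passing to a finite cover shows that $N$ is compact special.
\end{proof}

\subsection{Examples}

\begin{example}[The trefoil]
Let $\sigma=\{a,b,c\}$ be the central triangle of the trefoil graph. For the BBG, the plane $E_\sigma$ contains the three distinct lines spanned by $a-b$, $b-c$, and $c-a$, so the basis condition fails. Since this BBG is CAT(0), the condition of being CAT(0) cannot be added to Theorem~\ref{thm:A}. More generally, for the $2$-dimensional complexes in \cite[Theorem A]{CR22}, a crowned triangle in the sense of that paper rules out every condition in Theorem~\ref{thm:A}.
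\end{example}

\begin{example}[A flat of low dimension that branches in codimension two]\label{ex:low}
Start with a clique $\sigma=\{v_1,v_2,v_3,v_4\}$. For each $i$ modulo $4$, add a vertex $w_i$ adjacent to $v_i$ and $v_{i+1}$. Then glue a complete graph on $d\ge5$ vertices along the edge $\{v_1,w_1\}$. The flag complex of the resulting graph $\Gamma$ is contractible. The non-zero subspaces $E_{\sigma\cap\tau}$ with $\tau\ne\sigma$ are four distinct lines in the $3$-dimensional space $E_\sigma$, so $BB_\Gamma$ is not coarse median. No other maximal clique violates the basis condition. The obstruction is thus carried by a $3$-flat that branches only along lines, in a group that contains $\zz^{d-1}$.
\end{example}

\begin{example}[Dependence on the character]
Return to the trefoil graph, and let $\varphi$ be $0$ on $a$ and $1$ on the other five vertices. The link of $a$ is a path, and deleting $a$ leaves a contractible complex. So $\ker\varphi$ is of type $FP_\infty$ by Theorem~\ref{thm:MMV}. The three edges of $\sigma$ now give only two lines, spanned by $a$ and by $b-c$. Each outer triangle contains only one such line. So the basis condition holds and $\ker\varphi$ is compact special. The same RAAG therefore has two characters with kernels of type $F$, one kernel compact special and the other not even coarse median.
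\end{example}

\end{document}
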